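\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Non-vanishing of even trivalent graph homology]
{Non-vanishing of even trivalent graph homology in degrees divisible by four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of edge-ordered trivalent graphs modulo the IHX
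relation is non-zero in every degree $k\ge 12$ divisible by $4$. The proof
also confirms Willwacher's conjecture on the top cohomology of Kontsevich's
even graph complex in loop orders $13$ and $14$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\A_k$ be the rational vector space spanned by connected trivalent graphs
with $2k$ vertices, oriented by an ordering of their edges, modulo the IHX
relation. The number $k$ is called the degree. This space is the top
cohomology of Kontsevich's even graph complex \cite{Kon94} in loop order
$k+1$. Watanabe \cite{Wat18,Wat21} disproved the $4$--dimensional Smale
conjecture by showing that $\pi_kB\Diff(D^4,\partial)\otimes\R$ surjects onto
$\A_k\otimes\R$. By Chan, Galatius and Payne \cite{CGP21}, the same space
describes the top weight part of the middle cohomology of the moduli space of
curves of genus $k+1$. In both cases one needs to know when $\A_k$ is non-zero.

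For the vertex-oriented graphs of knot theory, Lie algebras supply non-zero
classes in every degree. What has been known about $\A_k$ comes instead from
computer calculations \cite{BM01,BW24,Wil25}. For $k\le 11$ it has dimension
$1$ if $k=2,5,9$, and vanishes otherwise. Willwacher
\cite[Section 2]{Wil25} obtained the bound $\dim\A_k\le1$ for $k=12,13$, noted
that no matching lower bound was known, and conjectured that equality holds.
Infinite families of classes of positive cohomological degree in the graph
complex were found by Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{KWZ17},
by Payne and Willwacher \cite{PW21}, and by Brown and Schnetz \cite{BS24}.
Their arguments do not show that infinitely many of these classes are
trivalent.

Here we prove that $\A_k\ne0$ for $k=12,16,20,\dots$ (Theorem
\ref{thm.main}). An intermediate step yields $\A_k\neq0$ for
$k=5,9,13,\dots$ as well, so both cases of Willwacher's conjecture follow
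(Corollary \ref{cor.conj}). The main tool is taken from the work of Moskovich
and Ohtsuki on $3$--loop Jacobi diagrams \cite{MO07}. Following Nakatsuru,
they record the legs of a tetrahedral diagram by a polynomial in four
variables attached to the faces, so that skew symmetry forces a factor of the
discriminant. We attach variables to the faces of all thickenings of a
diagram, of any genus. Cutting a trivalent graph open at two vertices leaves
six legs, and six is the degree of the discriminant in four variables. The
coefficient of this discriminant turns out to be a linear functional on
$\A_k$. We evaluate it on a primitive of a Massey product of three wheel
classes, whose existence follows from \cite{KWZ17}. The value is one
coefficient of an explicit polynomial, which we find by letting one variable
tend to infinity. The degrees $k\equiv2,3 \pmod 4$ are not decided by this
method.

Section \ref{sec.def} contains the definitions and the quoted results about
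the graph complex. Section \ref{sec.triv} passes from graphs to Jacobi
diagrams and from these to polynomials, and proves the main theorem. The
polynomial coefficient needed there is computed in Section \ref{sec.lem}.

\section{Graphs and Jacobi diagrams}
\label{sec.def}

This section fixes our conventions. General references for the graph complex
are \cite{Kon94,Wil15}.

An {\it orientation} of a graph $G$ is an ordering $e_1\wedge\dots\wedge e_r$
of its edges up to even permutations, and we write $|G|=r$. Reversing the
orientation negates the graph, so a graph with a double edge is zero. A newly
created edge is always placed first. If $G$ has orientation $e\wedge\alpha$,
then the graph $G-e$ obtained by deleting $e$ has orientation $\alpha$. The
{\it loop order} of a connected graph is its first Betti number.

The {\it graph complex} $\GC$ is spanned over $\Q$ by connected oriented graphs
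without self-loops whose vertices have valence at least $3$. We grade it by
the number of edges. Let $\delta G$ be the sum of all ways of splitting a
vertex of $G$ into two vertices of valence at least $3$ joined by a new edge.
Let $\nabla G$ be the sum of all ways of joining two non-adjacent vertices by a
new edge. Let $G\circ G'$ be the sum of all ways of replacing a vertex $v$ of
$G$ by $G'$ and reattaching the edges at $v$ to vertices of $G'$, with the
edges of $G$ ordered before those of $G'$. We put
$$
[G,G']=G\circ G'-(-1)^{|G||G'|}\,G'\circ G,\qquad d=\delta+\nabla .
$$
Then $\delta^2=\nabla^2=\delta\nabla+\nabla\delta=0$, and $(\GC,d)$ is a
differential graded Lie algebra \cite{KWZ17,Wil15}.

The {\it excess} of $G$ is the sum of $(\mbox{valence}-3)$ over its vertices.
It is lowered by $1$ under $\delta$ and raised by $2$ under $\nabla$, and every
term of a bracket has excess at least $3$. The {\it IHX relation} states that
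the three splittings of a $4$--valent vertex add up to zero. Thus $\A_k$ is
the span of the trivalent graphs with $3k$ edges, modulo the image under
$\delta$ of the graphs of excess $1$.

\begin{thm}
\label{thm.quoted}
\begin{enumerate}
\item[(i)] {\rm (\cite{KWZ17}; see \cite[Section 2]{Wil25} and, for the dual
statement, \cite{PaW26}.)} We have $H^r(\GC,d)=0$ unless $r\equiv2 \pmod 4$.
For each odd $a\ge3$ there is a $d$--cocycle with $2a$ edges in which the
wheel with $a$ spokes has a non-zero coefficient.
\item[(ii)] {\rm (\cite{CGV05}, \cite[Appendix F]{Wil15}.)} The graphs without
a cut vertex span a differential graded Lie subalgebra $\GC'$, whose inclusion
in $\GC$ is a quasi-isomorphism for $\delta$.
\end{enumerate}
\end{thm}

Clearly $\nabla$ preserves $\GC'$. The filtration by loop order is finite in
each degree, so the inclusion is also a quasi-isomorphism for $d$. A wheel
never occurs in a $d$--coboundary, because contracting one of its edges
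produces a double edge and deleting one produces a bivalent vertex. Hence (i)
holds for $\GC'$ too.

By a {\it Jacobi diagram} we mean a graph with vertices of valence $1$ or $3$,
with a trivalent vertex in each component, and oriented as above by an
ordering of all its edges. Self-loops are allowed. An edge ending at a
univalent vertex is a {\it leg}. Let $\B$ be the span of the connected Jacobi
diagrams modulo IHX. A disconnected diagram appearing in a formula is read as
zero. We use three operations on $\B$.
\begin{itemize}
\item For $D$ of loop order $\ell$, put $\kappa D=2(\ell-1)D$. The factor
$2(\ell-1)$ is the number of trivalent vertices minus the number of legs.
\item $TD$ is the sum, over all sets of three univalent vertices of $D$, of
the diagram in which they are identified to one trivalent vertex. The edges
and their ordering are unchanged.
\item $\{D,D'\}$ is the sum of all ways of fusing a leg $l$ of $D$ and a leg
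$l'$ of $D'$ into one edge $e$. If $D$ and $D'$ are oriented by
$\alpha\wedge l$ and $l'\wedge\beta$, the result is oriented by
$\alpha\wedge e\wedge\beta$.
\end{itemize}

For a possibly disconnected diagram $L$ with univalent vertices $i\neq j$, let
$L_{ij}=L_{ji}$ be obtained by identifying $i$ with $j$ and attaching a new
leg there. The following is a standard consequence of IHX, and we check its
signs in our setting.

\begin{lem}
\label{lem.link}
If the univalent vertices of $L$ are partitioned into two sets $I$ and $J$,
then
$$
\sum_{\{i,j\}\subset I}L_{ij}=\sum_{\{i,j\}\subset J}L_{ij}.
$$
In particular, the sum of $L_{ij}$ over all pairs is zero.
\end{lem}

\begin{proof}
Fix $i$. For a half-edge $\eta$ at a vertex $u\ne i$, let $L^\eta$ be obtained
by attaching $i$ to the edge of $\eta$ near $u$, the short segment next to $u$
being the new edge. For a trivalent $u$, the three $L^\eta$ add up to zero by
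IHX. For $u=j$ univalent, $L^\eta=L_{ij}$.

The two terms belonging to an edge other than the leg at $i$ differ by a
transposition of edges, so they cancel. The leg at $i$ gives a single term.
This term is zero, since the other two terms of its IHX relation have double
edges. Therefore $\sum_{j\neq i}L_{ij}=0$. Now add these equations for
$i\in I$ and subtract those for $i\in J$.
\end{proof}

\section{Trivalent graphs}
\label{sec.triv}

In Section \ref{sec.cut} we express the differential and the bracket of the
graph complex in terms of Jacobi diagrams. In Section \ref{sec.poly} we
translate Jacobi diagrams into polynomials. These are combined in Section
\ref{sec.main} to prove the main theorem, and in Section \ref{sec.one} to
treat the degrees $k\equiv1\pmod4$.

\subsection{From graphs to Jacobi diagrams}
\label{sec.cut}

For a vertex $v$ of a graph $G$, let $G_v$ be $G$ {\it cut open} at $v$. That
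is, $v$ is replaced by one univalent vertex for each edge at $v$, and the
orientation is kept. This operation is familiar from Vogel's work
\cite{Vog11} and from the study of hairy graph complexes \cite{Ziv19}. We
define two linear maps $\GC\to\B$ by
$$
\bh(G)=\sum_v G_v,\qquad \br(G)=\sum_{(v,z)}(G-e)_v .
$$
The first sum is over the vertices $v$ such that all other vertices are
trivalent. The second is over the ordered pairs $(v,z)$ joined by an edge
$e$, such that $v$ has valence at least $4$, $z$ has valence $4$, and all
other vertices are trivalent. All diagrams obtained have at least three legs.

\begin{lem}
\label{lem.r}
Let $G,G'\in\GC'$. Modulo diagrams with fewer than three legs,
\begin{align}
\br(dG)&=\kappa\,\bh(G)+T\,\bh(G), \label{eq.rd}\\
\br([G,G'])&=2(-1)^{|G|}\,\{\bh(G),\bh(G')\}. \label{eq.rbr}
\end{align}
\end{lem}

\begin{proof}
The diagrams $G_v$ are connected, since $G$ has no cut vertex. In a term of
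$\br(\nabla G)$ the added edge must be $e$, because its ends have valence at
least $4$. So the term equals $G_v$, and $z$ is any vertex of $G$ other than
$v$ which is not adjacent to $v$. There are $2(\ell-1)$ of these, where $\ell$
is the loop order of $G_v$. Hence $\br(\nabla G)=\kappa\,\bh(G)$.

We sort the terms of $\br(\delta G)$ by which of $v,z$ arise from the split
vertex. If both do, then $e$ is the new edge, and these terms add up to
$T\,\bh(G)$. If only $v$ does, the other new vertex is trivalent. For each
$e$ we then get $-\sum L_{ij}$ over all pairs, where $L$ is $G-e$ cut open at
the split vertex, and this is zero by Lemma \ref{lem.link}. If only $z$ does,
the split vertex is $5$--valent, and after $e$ is deleted the six relevant
splittings form twice an IHX relation. If neither does, the terms form IHX
relations. This proves (\ref{eq.rd}).

Consider a term of $\br(G\circ G')$, in which $G'$ is inserted at a vertex $u$
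of $G$. The edges at $u$ can be reattached only to $v$ and $z$. They cannot
all go to $z$, which is $4$--valent. If they all go to $v$, the resulting
diagram is disconnected. So $v$ and $z$ both lie in $G'$, exactly one edge $l$
goes to $z$, and the others go to $v$. The edge $e$ is then a leg $l'$ of
$G'_v$, and the term is obtained by fusing the leg $l$ of $G_u$ with $l'$.

Write the orientations of $G$ and $G'$ as $\alpha\wedge l$ and
$l'\wedge\beta$. Deleting $l'$ from their product gives
$(-1)^{|G|}\alpha\wedge l\wedge\beta$. The same diagram arises from
$(-1)^{|G||G'|}G'\circ G$ by deleting $l$, which gives
$(-1)^{|G|-1}\alpha\wedge l'\wedge\beta$. Subtracting, we get (\ref{eq.rbr}).
\end{proof}

For an edge $e$ of $G$, let $G^e$ be $G-e$ cut open at both ends of $e$. A
graph of excess $2$ has either two $4$--valent vertices or one $5$--valent
vertex, and we put
$$
\by(G)=\sum_{e\ \text{joins two $4$--valent vertices}}G^e
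\ -\sum_{e\ \text{meets a $5$--valent vertex}}G^e .
$$
For any other excess we put $\by(G)=0$. Let $\bh_6$ be the part of $\bh$ with
six legs.

\begin{lem}
\label{lem.y}
We have $\by(\delta G)=\bh_6(G)$ for all $G\in\GC$. Moreover, $\by\nabla$
induces a linear map $\A_k\to\B$.
\end{lem}

\begin{proof}
We may assume that $G$ has excess $3$. A term of $\by(\delta G)$ consists of a
splitting and an edge $e$. If $e$ is the new edge, the split vertex is
$6$--valent. It has $10$ splittings into valences $(4,4)$ and $15$ into
$(5,3)$, so these terms give $-5\,\bh_6(G)$.

Now fix an edge $e$ of $G$. The terms in which the split vertex is not an end
of $e$ form IHX relations. In the other terms the new vertex away from $e$ is
trivalent, so the ends of $e$ have valences $(5,4)$ or $(6,3)$ in $G$. Put
$L=G^e$, and let $I$ and $J$ be the sets of univalent vertices coming from
the ends of larger and smaller valence. Moving a pair $\{i,j\}$ to the new
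trivalent vertex and then deleting $e$ gives $-L_{ij}$.

In the case $(5,4)$ the total is $-\sum_IL_{ij}+\sum_JL_{ij}$, which is zero by
Lemma \ref{lem.link}. In the case $(6,3)$ the total is
$\sum_IL_{ij}=\sum_JL_{ij}$. Here $J$ has two elements, and joining them
restores the trivalent end of $e$, so the total is $\bh_6(G)$. There are six
such edges $e$, and $-5+6=1$. This proves the first claim.

For $K$ of excess $1$ we obtain
$\by\nabla\delta K=-\by\delta\nabla K=-\bh_6(\nabla K)$. This is zero, since
each term of $\nabla K$ has at least two vertices which are not trivalent.
\end{proof}

Explicitly, for a trivalent graph $G$, the element $\by(\nabla G)$ is the sum
of all ways of cutting $G$ open at two non-adjacent vertices.

\subsection{From Jacobi diagrams to polynomials}
\label{sec.poly}

Let $\Lambda$ be the exterior algebra over $\Q$ on $q_0,q_1,q_2,\dots$. If we
send $q_{n_1}\cdots q_{n_b}$ to the skew symmetrization of
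$x_1^{n_1}\cdots x_b^{n_b}$, then $\Lambda^b$ becomes the space of skew
symmetric polynomials in $b$ variables, and $q_0q_1\cdots q_{b-1}$ becomes the
discriminant. We construct a map $\varphi\colon\B\to\Lambda$ with one variable
for each face. It is a signed form of Bar-Natan's map to marked surfaces
\cite{BN95}. The comparison of orientations comes from \cite{CV03}, and
related signed sums over ribbon graphs appear in Barannikov's work on the odd
matrix algebra \cite{Bar18}.

A {\it ribbon structure} $\rho$ on a connected diagram $D$ is a choice of
cyclic order at each trivalent vertex. It determines an orientation $o(\rho)$
of $H_1(D;\R)$, as follows. Direct the edges and order the vertices of $D$.
List the half-edges in two ways: edge by edge with the tail first, and vertex
by vertex following $\rho$. We call the choices {\it admissible} if the two
lists differ by an even permutation. Together with the ordering of the edges,
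they orient the chain spaces $C_1$ and $C_0$ of $D$. Take a vertex $w$ and
$1$--chains $\gamma_i$ such that $(w,\partial\gamma_1,\partial\gamma_2,\dots)$
is a positive basis of $C_0$. A basis $z$ of $H_1(D;\R)$ is positive for
$o(\rho)$ if $(z,\gamma_1,\gamma_2,\dots)$ is a positive basis of $C_1$.

Reversing an edge, or interchanging two vertices, reverses this orientation.
It also changes the parity of the permutation, since all valences are odd.
Hence $o(\rho)$ does not depend on the admissible choices. It is reversed when
the orientation of $D$, or the cyclic order at one vertex, is reversed.

\begin{lem}
\label{lem.ori}
\begin{enumerate}
\item[(i)] The two splittings of a $4$--valent vertex compatible with a given
cyclic order at that vertex induce opposite orientations of $H_1$.
\item[(ii)] If three univalent vertices are identified to a vertex with
cyclic order $(p,p',p'')$, the new orientation is
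$o(\rho)\wedge c_1\wedge c_2$. Here $c_1$ and $c_2$ are the cycles given by
paths in $D$ from $p$ to $p'$ and from $p$ to $p''$.
\item[(iii)] If a leg of $(D,\rho)$ is fused with a leg of $(D',\rho')$, the
new orientation is $o(\rho)\wedge o(\rho')$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let the cyclic order be $(1,2,3,4)$, and let $f_-,f_+$ be the halves of the
new edge. The two splittings contribute $(1,2,f_-,f_+,3,4)$ and
$(2,3,f_-,f_+,4,1)$ to the second list. These differ by a $4$--cycle. The same
directions and vertex order give the same orientation of $H_1$ in both cases,
as one sees by contracting the new edge, and they are admissible in just one.

(ii) Put $p,p',p''$ last among the vertices of $D$, and put the new vertex in
their place. The lists of half-edges do not change. For $D$ we may take
$c_1,c_2$ as the last two chains $\gamma_i$, and the remaining ones then serve
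for the new diagram. Moving the pair $c_1,c_2$ past them is an even
permutation.

(iii) Direct the leg $l$ of $D$ towards its univalent end $p$, and the leg
$l'$ of $D'$ away from its univalent end $p'$. Put $p$ last and $p'$ first.
Concatenating admissible choices and omitting $p,p'$ gives admissible choices
for the fused diagram. Use chains $(\gamma,l)$ for $D$ and $(l',\gamma')$ for
$D'$, with $\gamma$ and $\gamma'$ avoiding these legs. Then
$(\gamma,e,\gamma')$ serves for the fused diagram, and
$(z,\gamma,z',e,\gamma')$ is a positive basis of its $C_1$. The number of
vertices of $D$ is even, so $\gamma$ has even length, and it can be moved past
$z'$.
\end{proof}

Thicken $(D,\rho)$ to an oriented surface $S$. The univalent vertices become
marked points on its boundary. List the boundary circles as $F_1,\dots,F_b$,
and let $n_i$ be the number of marked points on $F_i$. A symplectic basis
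followed by $F_2,\dots,F_b$ orients $H_1(S;\R)=H_1(D;\R)$. Since
$\sum F_i=0$, this orientation is alternating in $F_1,\dots,F_b$. Let
$\eps(\rho)=\pm1$ compare it with $o(\rho)$, and put
$$
\varphi(D)=\sum_\rho\eps(\rho)\,q_{n_1}\cdots q_{n_b}.
$$
Each term is independent of the listing. The twelve choices of cyclic orders
at the two new vertices in an IHX relation cancel in pairs by Lemma
\ref{lem.ori}(i). So $\varphi$ is well defined on $\B$.

We define a bracket on $\Lambda$ by
$$
\{q_{m_1}\cdots q_{m_b},\,q_{n_1}\cdots q_{n_c}\}
=\sum_{i,j}(-1)^{i+j}m_in_j\;q_{m_i+n_j-2}
\prod_{i'\ne i}q_{m_{i'}}\prod_{j'\ne j}q_{n_{j'}} .
$$

\begin{lem}
\label{lem.phi}
We have $\varphi\{D,D'\}=\{\varphi D,\varphi D'\}$. There is a universal sign
$\tau=\pm1$ such that $\varphi(TD)=T\varphi(D)$, where $T$ acts on $\Lambda$ as
the even derivation with $Tq_m=\tau\binom m3q_{m-3}$.
\end{lem}

\begin{proof}
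Fusing two legs forms the boundary connected sum of the surfaces. If the two
circles involved are listed first, Lemma \ref{lem.ori}(iii) shows that the
signs $\eps$ multiply. This gives the first formula.

For the second, fix $\rho$. A term of $\varphi(TD)$ lying over $\rho$ is given
by three marked points with a cyclic order, and its surface is $S$ with a disc
attached at these points. We list first the circles affected by the
attachment, before and after it, and keep the order of the others. By Lemma
\ref{lem.ori}(ii), the sign of the term is $\eps(\rho)$ times a sign which
depends only on the oriented homeomorphism type of this configuration. The
other marked points play no part in it. By the classification of surfaces, the
second sign is constant in each of the following four cases.

{\it The points lie on three different circles.} These merge into one circle.
We list them in the order of the points. Reversing the cyclic order
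interchanges two of them, so it changes $\eps(\rho)$ and keeps the monomial.
These terms cancel.

{\it Two points lie on a circle $F$, and one on another circle $F'$.} Let $F$
and $F'$ carry $m$ and $m'$ marked points, and put $N=m+m'-3$. One arc of $F$
closes up to a circle with $j$ marked points, and the other merges with $F'$.
Each $j=0,\dots,m-2$ occurs $mm'$ times. Interchanging the roles of $F$ and
$F'$ changes $\eps(\rho)$. So the total is a multiple of
$$
\sum_{j=0}^{m-2}q_jq_{N-j}-\sum_{j=0}^{m'-2}q_jq_{N-j}
=\sum_{j=0}^{N}q_jq_{N-j}=0 .
$$

{\it The points lie on one circle, which is split into three.} Let the circle
carry $m$ marked points. Starting from any of the three points, each ordered
distribution of the other $m-3$ among the new circles occurs $m$ times. So the
total is a multiple of $\sum_{i+j+l=m-3}q_iq_jq_l=0$.

{\it The points lie on one circle, with the other cyclic order.} Then a handle
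is added, and the circle keeps $m-3$ marked points. The cycles $c_1,c_2$ can be
taken in the union of the disc and a collar of the circle. They are then
orthogonal to $H_1(S)$, and $c_1\cdot c_2$ is a sign $\tau$ independent of
$S$. These $\binom m3$ terms replace $q_m$ by $\tau\binom m3q_{m-3}$.
\end{proof}

It is convenient to use generating functions. For $s=(s_1,\dots,s_b)$ put
$$
Q(s)=\prod_{i=1}^b\Bigl(\sum_{m\ge0}\frac{q_ms_i^m}{m!}\Bigr),\qquad
X(s)=\frac13\sum_i s_i^3,\qquad \Delta(s)=\prod_{i<j}(s_j-s_i).
$$
We write $[t^a]$ for the coefficient of $t^a$. Let $s+v\epsilon_i$ be $s$ with
$v$ added to its $i$th entry. The definitions give
\begin{equation}
\label{eq.TQ}
TQ(s)=\frac\tau2X(s)\,Q(s),
\end{equation}
and they show that $\{Q(s),Q(v,-v)\}$ equals
$v\sum_is_i\bigl(Q(s+v\epsilon_i,-v)+Q(s-v\epsilon_i,v)\bigr)$. Hence, for odd
$c$,
\begin{equation}
\label{eq.brQ}
[v^c]\,\{Q(s),Q(v,-v)\}=2\,[v^c]\;v\sum_is_i\,Q(s+v\epsilon_i,-v).
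\end{equation}

Let $\omega_a$ be the circle with $a$ legs attached. Each of its thickenings
is an annulus, and moving one leg to the other side changes the sign.
Therefore
\begin{equation}
\label{eq.wheel}
\varphi(\omega_a)=\pm\,a!\,[t^a]\,Q(t,-t),\qquad T\varphi(\omega_a)=0 .
\end{equation}

\subsection{Degrees divisible by four}
\label{sec.main}

We can now prove the main result.

\begin{thm}
\label{thm.main}
If $k\ge12$ is divisible by $4$, then $\A_k\ne0$.
\end{thm}

\begin{proof}
Let $\lambda\colon\Lambda\to\Q$ be the coefficient of $q_0q_1q_2q_3$, so that
$\lambda Q(s)=\Delta(s)/12$ for $s=(s_1,\dots,s_4)$. By Lemma \ref{lem.y},
$\lambda\varphi\,\by\nabla$ is a linear functional on $\A_k$. We shall find an
element on which it is non-zero.

For $\xi\in\GC'$, let $\xi^{(\ell)}\in\Lambda$ be the image under $\varphi$ of
the part of $\bh(\xi)$ of loop order $\ell$. No vertex of a diagram $G_v$ meets
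two legs, as $G$ has no double edge. So there is no part of loop order $0$,
and the part of loop order $1$ is a combination of the $\omega_m$. Since $T$
raises the loop order by $2$, equation (\ref{eq.rd}) determines each
$\xi^{(\ell)}$ with $\ell\ge2$ from $\xi^{(\ell-2)}$ and $\br(d\xi)$.

For odd $a\ge3$, take a cocycle $\sigma_a\in\GC'$ as in Theorem
\ref{thm.quoted}. Its part of loop order $1$ under $\bh$ is a non-zero multiple
of $\omega_a$. By (\ref{eq.rd}) and (\ref{eq.wheel}), $\sigma_a^{(\ell)}=0$ for
$\ell\ge2$. After rescaling $\sigma_a$, we thus have
$$
\varphi\bh(\sigma_a)=[t^a]\,Q(t,-t).
$$

For odd $a,b\geq3$, the cocycle $[\sigma_a,\sigma_b]$ has $2(a+b)\equiv0\pmod4$
edges. Hence it equals $d\xi_{ab}$ for some $\xi_{ab}\in\GC'$ with $2(a+b)-1$
edges. A diagram of loop order $\ell$ with $N$ legs has $3(\ell-1)+2N$ edges,
so only even loop orders occur in $\bh(\xi_{ab})$. By (\ref{eq.rbr}) and
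(\ref{eq.brQ}),
$$
\varphi\br(d\xi_{ab})=8\,[t^au^b]\;tu\,Q(t+u,-t,-u),
$$
and this comes entirely from loop order $2$. We have
$X(t+u,-t,-u)=tu(t+u)$, and $\kappa=4j+2$ in loop order $2j+2$. Solving
(\ref{eq.rd}) by means of (\ref{eq.TQ}), we obtain
\begin{equation}
\label{eq.xiab}
\xi_{ab}^{(2j+2)}=2\Bigl(-\frac\tau8\Bigr)^{j}\,\frac{w_j}{j!}\;
[t^au^b]\;tu\,\bigl(tu(t+u)\bigr)^j\,Q(t+u,-t,-u),
\end{equation}
where
\begin{equation}
\label{eq.w}
w_j=\frac{j!}{\frac12\cdot\frac32\cdots(j+\frac12)} .
\end{equation}
If the number of legs would be less than three, both sides of
(\ref{eq.xiab}) are zero.

Now write $k=2n+6$ with $n\ge3$ odd, and take $(a,b,c)=(n+2,\,3,\,2n+5)$. The
element
$$
\eta=[\xi_{ab},\sigma_c]+[\xi_{bc},\sigma_a]+[\xi_{ca},\sigma_b]
$$
is a $d$--cocycle by the Jacobi identity. It has an odd number of edges, so
$\eta=d\xi$ for some $\xi\in\GC'$ with $2(a+b+c)-2=3k$ edges. Let
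$\xi_0$ be the trivalent part of $\xi$. All terms of $\eta$ have excess at
least $3$, so $\by(\eta)=0$. By Lemma \ref{lem.y},
$$
\by(\nabla\xi_0)=\by(\nabla\xi)=-\by(\delta\xi)=-\bh_6(\xi).
$$
The diagrams with $3k$ edges and six legs have loop order $2n+3$. It is
therefore enough to show that $\lambda\,\xi^{(2n+3)}\ne0$.

Let $R_j$ be the image under $\varphi$ of the part of $\br(\eta)$ of loop order
$2j+3$. By (\ref{eq.rbr}), (\ref{eq.brQ}) and (\ref{eq.xiab}), $R_j$ is the
sum, over the cyclic permutations of $(a,b,c)$, of
$$
-8\Bigl(-\frac\tau8\Bigr)^{j}\,\frac{w_j}{j!}\;[t^au^bv^c]\;
tuv\,\bigl(tu(t+u)\bigr)^j\sum_{i=1}^3s_i\,Q(s+v\epsilon_i,-v),
$$
where $s=(t+u,-t,-u)$. Equation (\ref{eq.rd}) reads
$4(j+1)\,\xi^{(2j+3)}=R_j-T\xi^{(2j+1)}$ for $0\le j\le n$, and
$T\xi^{(1)}=0$ by (\ref{eq.wheel}). Hence
$$
\xi^{(2n+3)}=\sum_{j=0}^n\frac{j!}{4\,(n+1)!}\Bigl(-\frac T4\Bigr)^{n-j}R_j .
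$$
We apply (\ref{eq.TQ}) and $\lambda$, and put $E_m=\Delta X^m$ and
\begin{equation}
\label{eq.Psi}
\begin{split}
\Psi(t,u;v)=\sum_{j=0}^nw_j\bigl(tu(t+u)\bigr)^j\Bigl(
&(t+u)\,E_{n-j}(t+u+v,-t,-u,-v)\\
&-t\,E_{n-j}(t+u,v-t,-u,-v)\\
&-u\,E_{n-j}(t+u,-t,v-u,-v)\Bigr).
\end{split}
\end{equation}
The result is
$$
\lambda\,\xi^{(2n+3)}=-\frac{(-\tau/8)^n}{6\,(n+1)!}\;
[t^{n+1}u^2v^{2n+4}]\bigl(\Psi(t,u;v)+\Psi(u,v;t)+\Psi(v,t;u)\bigr).
$$
This is non-zero for $n\ge3$ by Lemma \ref{lem.coef}. Hence $\xi_0\ne0$ in
$\A_k$.
\end{proof}

\begin{rem}
The coefficient in Lemma \ref{lem.coef} vanishes for $n=1$. This agrees with
the computer result $\A_8=0$.
\end{rem}

\begin{rem}
Let $d\ge4$ be even and let $k\ge12$ be divisible by $4$. Watanabe
\cite[Theorem 1.1]{Wat21} constructs a surjection from
$\pi_{(d-3)k}B\Diff(D^d,\partial)\otimes\R$ to $\A_k\otimes\R$, so this
homotopy group is rationally non-zero. He also shows in
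\cite[Section 1]{Wat21} that if $k$ is even and $\A_k\ne0$, then
$\pi_{(d-3)k}BC(D^{d-1})\otimes\R\ne0$, where $C$ denotes the group of
pseudo-isotopies. This hypothesis had been verified only for $k=2$. Finally,
\cite{CGP21} identifies the weight $6k$ part of $H^{3k}(\mathcal M_{k+1};\Q)$
with the dual of $\A_k$, so it is non-zero too.
\end{rem}

\subsection{Degrees congruent to one modulo four}
\label{sec.one}

Formula (\ref{eq.xiab}) already contains a second, simpler family of classes.
For it we cut at one vertex and use three faces.

\begin{prop}
\label{prop.one}
If $k\ge5$ and $k\equiv1\pmod4$, then $\A_k\ne0$.
\end{prop}

\begin{proof}
Let $K$ have excess $1$, with $4$--valent vertex $z$. In $\bh(\delta K)$, the
cuts at old vertices form IHX relations. The cuts at the new vertices give the
sum of $(K_z)_{ij}$ over all pairs, which is zero by Lemma \ref{lem.link}. So
$\bh$ induces a map $\A_k\to\B$.

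Write $k=2j+3$ with $j$ odd, and take $(a,b)=(2j+3,j+2)$. Then $\xi_{ab}$ has
$3k$ edges, and $\varphi\bh$ sends its trivalent part to $\xi_{ab}^{(2j+2)}$.
We have $\Delta(t+u,-t,-u)=2t^3+3t^2u-3tu^2-2u^3$. By (\ref{eq.xiab}), the
coefficient of $q_0q_1q_2$ in $\xi_{ab}^{(2j+2)}$ is a non-zero multiple of
$$
[t^{j+2}u]\;(t+u)^j\,(2t^3+3t^2u-3tu^2-2u^3)=2j+3 . \qedhere
$$
\end{proof}

Combining Theorem \ref{thm.main} and Proposition \ref{prop.one} with the
computer-assisted bounds $\dim\A_{12}\le1$ and $\dim\A_{13}\le1$ of
\cite{Wil25}, we obtain Willwacher's conjecture.

\begin{cor}
\label{cor.conj}
The top cohomology of the even graph complex is one-dimensional in loop
orders $13$ and $14$. That is, $\dim\A_{12}=\dim\A_{13}=1$.
\end{cor}

\section{A lemma on skew symmetric polynomials}
\label{sec.lem}

It remains to compute the coefficient used at the end of the proof of Theorem
\ref{thm.main}. Recall that $E_m=\Delta X^m$ is a skew symmetric polynomial in
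four variables, and that $w_j$ and $\Psi$ are defined by (\ref{eq.w}) and
(\ref{eq.Psi}).

\begin{lem}
\label{lem.coef}
For $n\ge1$, the coefficient of $t^{n+1}u^2v^{2n+4}$ in
$\Psi(t,u;v)+\Psi(u,v;t)+\Psi(v,t;u)$ is
$$
-\frac83\,(n-1)(n+1)(n+3)(2n+5)\,w_n .
$$
\end{lem}

\begin{proof}
We expand in descending powers of $v$. We may work modulo the ideal
$I=(t^{n+2},u^{n+2})$, which does not affect the coefficient of $t^{n+1}u^2$.

Suppose that $s=(x+A,\,x-A,\,p,\,p')$ with $p+p'=-2x$. Then $X(s)$ is $2xA^2$
plus a term independent of $A$, and $\Delta(s)$ is odd in $A$ with leading
term $2(p-p')A^5$. So $E_m(s)$ is an odd polynomial in $A$, and
\begin{equation}
\label{eq.lead}
E_m(s)=2(p-p')(2x)^mA^{2m+5}+O(A^{2m+3}).
\end{equation}

We first consider $\Psi(t,u;v)$. Up to permutations, its three arguments have
the above form with $A=v+x$, where $2x$ is $t+u$, $-t$ and $-u$ respectively.
Only the summand $j=0$ reaches degree $2n+4$ in $v$. By (\ref{eq.lead}), the
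coefficient of $v^{2n+4}$ in $E_n$ is $\pm(2n+5)(p-p')(2x)^{n+1}$. So the
second and third terms contribute elements of $I$. For the first term the
permutation is even and $(p,p')=(-t,-u)$. Hence
\begin{equation}
\label{eq.first}
[v^{2n+4}]\,\Psi(t,u;v)\equiv(2n+5)\,w_0\,(u-t)(t+u)^{n+2}\pmod I.
\end{equation}

Next we consider $\Psi(v,t;u)$. With $m=n-j$, its $j$th summand is $w_j$ times
\begin{multline*}
\bigl(tv(v+t)\bigr)^j\Bigl((v+t)\,E_m(v+t+u,-v,-t,-u)\\
-v\,E_m(v+t,u-v,-t,-u)-t\,E_m(v+t,-v,u-t,-u)\Bigr).
\end{multline*}
In the last term $2x=t$ and $A=v+t/2$, and $v(v+t)=A^2-t^2/4$. So this term is
odd in $A$, of degree at most $2n+5$, and its coefficient of $A^{2n+5}$ is
divisible by $t^{n+1}$. Its coefficient of $v^{2n+4}$ therefore lies in $I$.

In the first two terms $2x=t+u$ and $(p,p')=(-t,-u)$. They involve the same
odd polynomial $H(A)$, of degree $M=2m+5$ and with leading coefficient
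$H_0=2(u-t)(t+u)^m$. Expanding, we find
\begin{multline*}
(v+t)\,H\Bigl(v+\frac{t+u}2\Bigr)-v\,H\Bigl(v+\frac{t-u}2\Bigr)\\
=H_0\,(t+Mu)\Bigl(v^{M}+\frac M2\,t\,v^{M-1}\Bigr)+O(v^{M-2}).
\end{multline*}
We multiply by $(tv(v+t))^j=t^j(v^{2j}+jt\,v^{2j-1}+\cdots)$. Since
$M/2+j=(2n+5)/2$, we get, modulo $I$,
\begin{equation}
\label{eq.second}
[v^{2n+4}]\,\Psi(v,t;u)\equiv(2n+5)(u-t)\sum_{j=0}^nw_j\,(t+u)^m\,t^{j+1}
\bigl(t+(2m+5)u\bigr).
\end{equation}

By the skew symmetry of $E_m$, we have $\Psi(u,v;t)=-\Psi(v,u;t)$. So the
remaining contribution is obtained from (\ref{eq.second}) by interchanging $t$
and $u$ and changing the sign. We add the three contributions and set $t=1$.
The required coefficient is then $-(2n+5)\,\Theta$, where $\Theta$ is the
coefficient of $u^2$ in
$$
(1-u)\Bigl(w_0(1+u)^{n+2}+\sum_{j=0}^nw_j(1+u)^m
\bigl(1+(2m+5)u+u^{j+1}(u+2m+5)\bigr)\Bigr).
$$
The terms with the factor $u^{j+1}$ matter only for $j=0,1$. Using $w_0=2$ and
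$w_1=4/3$, we obtain
\begin{align*}
\Theta&=w_0\,\frac{(n+2)(n-1)}2+w_0\,(2n^2+3n-4)+w_1\,(2n+3)
+\sum_{j=0}^nw_j\,\frac{5m^2+3m-10}2\\
&=\frac{15n^2+29n-18}3+\sum_{j=0}^nw_j\,\frac{5m^2+3m-10}2 .
\end{align*}

The last sum telescopes. Put
$$
P(j)=j^2-\frac{10n+9}3\,j+\frac{15n^2+29n-18}3 .
$$
Direct expansion, with $m=n-j$, gives
$$
(j+1)P(j+1)-\Bigl(j+\frac12\Bigr)P(j)=\frac{5m^2+3m-10}2 .
$$
Since $(j+1)w_j=(j+\frac32)w_{j+1}$ and $\frac12w_0=1$, the sum equals
$(n+1)\,w_nP(n+1)-P(0)$. The term $-P(0)$ cancels the first term of $\Theta$,
and $P(n+1)=\frac83(n-1)(n+3)$. Therefore
$\Theta=\frac83(n-1)(n+1)(n+3)\,w_n$, which proves the lemma.
\end{proof}

\end{document}
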